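\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Mp}{\mathbf{M}(p)}
\newcommand{\Mplus}{\mathbf{M}^+(p)}
\newcommand{\ND}{\mathbf{N}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\scal}{\langle}{\rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
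\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Gaussian coupling for slowly mixing random fields]
{Sharp Gaussian coupling and deviation inequalities for slowly mixing random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random fields on $\Z^d$ which are strongly mixing at a polynomial
rate corresponding to a weak moment of order $p>2$, and whose covariance is
nondegenerate. In a cube with $n$ points, we couple such a field with a
Gaussian field so that all rectangular sums differ by less than $x$, except
with probability $Cnx^{-p}$. We also obtain the Koml\'os--Major--Tusn\'ady
rate $o(n^{1/p})$ almost surely, and a maximal Fuk--Nagaev inequality. The
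results hold for every $d$ and every $p>2$, with no logarithmic loss.
Examples show that they are sharp.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $S_k$ be the centered partial sums of a bounded observable of a stationary
Markov chain which mixes at the rate $n^{1-p}$, with $p>2$. Refining the
Fuk--Nagaev inequality of Rio~\cite{rio_book}, Dedecker, Gou\"ezel and
Merlev\`ede~\cite{DGM} proved that
\begin{equation}\label{eq:DGM}
\p\Big(\max_{k\le n}\abs{S_k}\ge x\Big)\le Cnx^{-p}+C\exp\big(-x^2/(Cn)\big).
\end{equation}
Their guiding principle is that these sums resemble sums of independent
variables with a weak moment of order $p$. In the independent case,
\eqref{eq:DGM} reflects a much stronger fact, due to Koml\'os, Major and
Tusn\'ady~\cite{KMT,major} and to Sakhanenko~\cite{sakhanenko}: the whole path
can be coupled with a Gaussian path. The term $nx^{-p}$ is then the tail of
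the coupling error, and this error is almost surely $o(n^{1/p})$ under a
moment of order $p$. For dependent sequences, this rate has been reached for
functions of i.i.d.\ variables~\cite{BLW,li_wu} and, up to a logarithm, under
strong mixing when $p\le3$~\cite{merlevede_rio}.

Much less is known for fields indexed by $\Z^d$, where one has to control the
sums over all the boxes of a cube of side $N$. Under mixing or association
conditions, the approximations of~\cite{berkes_morrow,balan,bulinski_shashkin}
gain only a small power over the order $N^{d/2}$ of the sums. For i.i.d.\
fields, Rio~\cite{rio93} obtained the rate $N^{d/p}+N^{(d-1)/2}$ up to
logarithms, and he removed the second term when $d=2$~\cite{rio97}. Recently,
Bonnerjee and Karmakar~\cite{BK} extended the rate $N^{d/p}+N^{(d-1)/2}$,
again up to logarithms, to stationary functions of i.i.d.\ fields. They showed
that the second term is unavoidable when a dependent field is compared with a
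white noise. For the comparison with a Gaussian field of the same covariance,
their method stops at $N^{d/4}$.

In this paper we prove the coupling form of the above principle for strongly
mixing fields, in every dimension and for every $p>2$. The field need not be
Markovian, stationary, or a function of independent variables.

\smallskip

We now describe the setting. Distances in $\Z^d$ are measured with the sup
norm $\abs{\cdot}$. A \emph{box} is a product of $d$ intervals of $\Z$, and
$\Lambda_N=\{1,\dots,N\}^d$. For a field $y=(y_i)$ and a finite set $A$, put
\[
S_A(y)=\sum_{i\in A}y_i,\qquad S^*_A(y)=\max_{R\text{ box}}\abs{S_{R\cap A}(y)}.
\]
The strong mixing coefficient $\alpha(\mathcal A,\mathcal B)$ of two
$\sigma$-fields is the supremum of $\abs{\p(A\cap B)-\p(A)\p(B)}$ over
$A\in\mathcal A$ and $B\in\mathcal B$. Given $\sigma$-fields
$(\calF_i)_{i\in\Z^d}$, write $\calF_A=\bigvee_{i\in A}\calF_i$ and
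\[
\alpha(r)=\sup\{\alpha(\calF_Q,\calF_A)\,:\, Q\text{ is a cube of side at most }200r,\
\dist(Q,A)\ge r\}.
\]
The number $200$ is only a convenient value. Our assumption allows for
truncation and for local approximation of the field.

\begin{definition}
Let $p>2$. A centered field $X=(X_i)_{i\in\Z^d}$ satisfies $\Mp$ if there are
a constant $K\ge1$, powers of two $1\le r_0\le r_1\le\cdots$ with
$r_{k+d}\le2r_k$, and centered variables $X^{(k)}_i$, measurable with respect
to $\calF_{\{i'\,:\,\abs{i'-i}\le r_k\}}$, such that
$\abs{X_i^{(k)}}\le K2^kr_k^{-d}$ and
\[
\varepsilon_k\coloneqq 2^{-k}\sup_i\E\abs{X_i-X_i^{(k)}}+r_k^{-d}\alpha(r_k)\le K2^{-kp}
\qquad(k\ge0).
\]
It satisfies $\Mplus$ if moreover $\sum_k2^{kp}\varepsilon_k<\infty$. It
satisfies $\ND$ if there is $\kappa>0$ such that
$\var(\sum w_iX_i)\ge\kappa\sum w_i^2$ for every finitely supported $(w_i)$.
\end{definition}

The case to keep in mind is that of uniformly bounded, $\calF_i$-measurable
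variables $X_i$. Taking $X^{(k)}=X$ and $r_k=2^{\lfloor k/d\rfloor}$, one sees
that $\Mp$ holds if
\[
\alpha(r)=O(r^{-d(p-1)}).
\]
This is the rate $n^{1-p}$ of~\cite{DGM}, with time replaced by volume. In
general, $\Mp$ plays the role of a weak moment of order $p$, and $\Mplus$ that
of a strong moment.

A \emph{Gaussian version} of $X$ is a centered Gaussian field with the same
covariances as $X$. The probability space is enlarged whenever necessary.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $p>2$, and let $X$ satisfy $\Mp$ and $\ND$.
\begin{enumerate}
\item For any cube $\Lambda$ with $n$ points and any $x>0$, there is a
Gaussian version $Z$ of $X$ such that
\begin{equation}\label{eq:main}
\p\big(S^*_\Lambda(X-Z)\ge x\big)\le Cnx^{-p},
\end{equation}
where $C$ depends only on $d$, $p$, $K$, $r_0$ and $\kappa$.
\item If $\Mplus$ holds, there is a Gaussian version $Z$ of $X$ such that
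\begin{equation}\label{eq:as}
S^*_{\Lambda_N}(X-Z)=o(N^{d/p})\quad\text{almost surely.}
\end{equation}
\end{enumerate}
\end{theorem}

The next two statements do not require $\ND$. The first one is
inequality~\eqref{eq:DGM} for random fields. The second one concerns the
classical approximation by a Brownian sheet.

\begin{corollary}\label{cor:FN}
Assume $\Mp$. There is $C>0$ such that, for any cube $\Lambda$ with $n$ points
and any $x>0$,
\[
\p\big(S^*_\Lambda(X)\ge x\big)\le Cnx^{-p}+C\exp\big(-x^2/(Cn)\big).
\]
\end{corollary}

\begin{corollary}\label{cor:sheet}
Let $X$ be stationary and satisfy $\Mplus$, with
$\sigma^2=\sum_h\cov(X_0,X_h)>0$. There is a field $W$ of independent standard
Gaussian variables such that
\[
S^*_{\Lambda_N}(X-\sigma W)=o(N^{d/p})+O\big(N^{(d-1)/2}\sqrt{\log N}\big)
\quad\text{almost surely.}
\]
\end{corollary}

\begin{remark}\label{rem:N}
For a stationary field, $\ND$ means that the spectral density does not vanish.
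In this case Theorem~\ref{thm:main} remains true if the spectral density is
only assumed positive on the coordinate hyperplanes (see
Section~\ref{sec:cor}); the constant then depends on this density. We do not
know whether $\ND$ can be dropped altogether. Note also that the coupling in
Item~(1) depends on $x$.
\end{remark}

\begin{remark}
Unlike a deviation inequality, \eqref{eq:main} gives exact asymptotics. Taking
$x=\sqrt n/\log n$, one finds that the probability that $S_\Lambda(X)$ exceeds
$z$ standard deviations is equivalent to the Gaussian tail, uniformly in
$0\le z\le\sqrt{a\log n}$, for any $a<p-2$.
\end{remark}

Here are some situations covered by the assumptions.
\begin{enumerate}
\item \emph{Unbounded mixing fields.} Assume that $X_i$ is
$\calF_i$-measurable and that $\alpha\le\bar\alpha$, with $\bar\alpha$
nonincreasing. Let $\bar\alpha^{-1}(u)=\min\{r\ge1:\bar\alpha(r)\le u\}$ and
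$\sfQ(u)=\sup_i\inf\{t\geq 0:\p(\abs{X_i}>t)\le u\}$. We check in
Section~\ref{sec:cor} that $\Mplus$ follows from
\begin{equation}\label{eq:quantile}
\int_0^1\bar\alpha^{-1}(u)^{d(p-1)}\,\sfQ(u)^p\dd u<\infty .
\end{equation}
This is the $d$-dimensional form of the condition in Rio's Rosenthal
inequality~\cite{rio_book}. For an i.i.d.\ field, it reads
$\E\abs{X_0}^p<\infty$.

\item \emph{Fields which are not mixing.} A uniformly bounded field satisfies
$\Mp$ if
\[
\alpha(r)+\sup_i\E\abs[\big]{X_i-\E(X_i\mid\calF_{i'},\ \abs{i'-i}\le r)}=O(r^{-d(p-1)}).
\]
This covers bounded finitary factors of i.i.d.\ fields whose coding radius has
tails $O(r^{-d(p-1)})$. It also covers Lipschitz functions of the
autoregressive chain with Bernoulli innovations discussed in~\cite{DGM}.

\item \emph{Markov chains.} If $d=1$, then $\alpha(r)\le3\beta(r)$, where
$\beta$ is the usual coefficient of absolute regularity. So $\Mp$ holds for
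centered bounded functions of the renewal and Harris chains
of~\cite[Section~4]{DGM}. However, $\Mp$ is a two-sided condition, and we do
not claim that it follows from the one-sided condition of~\cite{DGM}, or from
the functional dependence condition of~\cite{BK}.
\end{enumerate}

The proof has two parts. Section~\ref{sec:coupling} gives a coupling for sums
of bounded mixing vectors, with constants independent of the dimension of the
space. Applied directly to boxes, it would lose powers of $\log n$. In
Section~\ref{sec:upper} we avoid this loss by removing the rare large
fluctuations of the field before coupling, and absorbing them into the
Gaussian field afterwards. Section~\ref{sec:lower} shows that both items of
Theorem~\ref{thm:main} are sharp.

\section{Coupling for sums of mixing random vectors}\label{sec:coupling}

We write $a\ll b$ when $a\le Cb$ for a constant $C$. Mixing will be used
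through the inequality of Dehling and
Philipp~\cite[Lemma~2.2]{dehling_philipp}: if $\xi$ and $\xi'$ take values in
the unit ball of a Euclidean space, then
\begin{equation}\label{eq:DP}
\abs{\E\scal{\xi,\xi'}-\scal{\E\xi,\E\xi'}}\le10\,\alpha(\sigma(\xi),\sigma(\xi')).
\end{equation}

\subsection{A deviation inequality}

The useful feature of the next lemma is that the mixing term is not multiplied
by the number of coordinates.

\begin{lemma}\label{lem:dev}
Let $(\phi_b)$ be a finite family of centered random vectors in $\R^m$, with
Euclidean norms at most $A$, divided into at most $\Delta$ classes. Let
$\alpha_b$ be the strong mixing coefficient between $\phi_b$ and the
collection of the other vectors of its class, and let
$v_k=\sum_b\E\phi_{b,k}^2$. Then, for any $t_1,\dots,t_m>0$,
\[
\E\max_k\Big(\abs[\Big]{\sum_b\phi_{b,k}}-e^Av_k-t_k\Big)_+
\ll\sum_ke^{-t_k/\Delta}+\sum_b\alpha_b ,
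\]
where the implied constant depends only on $A$ and $\Delta$.
\end{lemma}

\begin{proof}
Adding the bounds for the different classes and for the two signs, we may
assume that $\Delta=1$ and omit the absolute value. Number the vectors from
$1$ to $B$, and put
\[
w_{b,k}=\frac{e^{\phi_{b,k}}}{\E e^{\phi_{b,k}}},\qquad
M_b=1+\sum_ke^{-t_k}\prod_{b'\le b}w_{b',k}.
\]
We have $1\le\E e^{\phi_{b,k}}\le\exp(e^A\E\phi_{b,k}^2)$. Hence the maximum to
be estimated is at most $\log M_B$, and the centered vector $(w_{b,k}-1)_k$ has
norm at most $2Ae^A$. Moreover,
\[
\log M_b-\log M_{b-1}\le\sum_k(w_{b,k}-1)\,\frac{e^{-t_k}\prod_{b'<b}w_{b',k}}{M_{b-1}} .
\]
The fractions form a vector of norm at most $1$, which depends only on
$\phi_1,\dots,\phi_{b-1}$. By~\eqref{eq:DP}, the right hand side has
expectation at most $20Ae^A\alpha_b$. It remains to sum over $b$ and to use
$\log M_0\le\sum_ke^{-t_k}$.
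\end{proof}

\subsection{The coupling}

Let $\ell_1,\dots,\ell_m$ be linear forms on a finite-dimensional space $E$,
such that $\norm y=(\sum_k\ell_k(y)^2)^{1/2}$ is a norm. Let $Z^0$ be a
nondegenerate centered Gaussian vector in $E$, and write
$\sigma(\ell)^2=\E\,\ell(Z^0)^2$ for a linear form $\ell$. Let $(\xi_b)$ be a
finite family of centered random vectors in $E$. The indices carry a reflexive
and symmetric relation $\sim$, for which each index has at most $\Delta$
neighbors. Put
\[
S=\sum_b\xi_b,\qquad T_b=\sum_{b'\sim b}\xi_{b'} .
\]
We assume that, for some numbers $\delta_b\le1$,
\begin{equation}\label{eq:hyp}
\max(\norm{\xi_b},\norm{T_b})\le\delta_b,\qquad
\sum_b\E\,\ell(\xi_b)^2\le\Delta\,\sigma(\ell)^2\quad\text{for every linear form }\ell .
\end{equation}
The indices are divided into at most $\Delta$ classes, and $\alpha_b$ denotes
the strong mixing coefficient between $(\xi_b,T_b)$ and the collection of the
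other pairs of its class. Finally, let
\begin{gather*}
\tau(\ell)=\sup_{\sigma(\ell')\le1}
\abs[\Big]{\E\,\ell(Z^0)\ell'(Z^0)-\sum_b\E\,\ell(\xi_b)\ell'(T_b)},\\
a_k=\log^2(e+\sigma(\ell_k))+\tau(\ell_k),\qquad
\Psi_t(y)=\max_k(\abs{\ell_k(y)}-t_k)_+ .
\end{gather*}

\begin{proposition}\label{prop:coupling}
Let $\Xi$ be any finite-dimensional random vector. There are random vectors
$Z$ and $V$ such that $Z$ is distributed as $Z^0$ and independent of $\Xi$,
and the following holds. For every norm $\calN$ on $E$,
\begin{equation}\label{eq:V}
\E\,\calN(V)\le\sum_b\E\,\calN(m_b),\qquad\text{where }m_b=\E(\xi_b\mid\Xi,\,S-T_b).
\end{equation}
For every $q\ge2$ there is $C=C(q,\Delta)$ such that, if $t_k\ge Ca_k$ for all
$k$,
\begin{equation}\label{eq:U}
\E\,\Psi_t(S-Z-V)\le C\sum_b(\alpha_b+\delta_b^q)+C\sum_ka_k^q\,t_k^{1-q}.
\end{equation}
\end{proposition}

We interpolate between $S$ and $Z^0$, and follow a velocity field given by a
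conditional expectation, as in~\cite{LNP,bonis,fang_koike}. The velocity comes
from Stein's expansion for locally dependent sums (see~\cite{bolthausen} for
mixing fields). It is not unique, and the way we choose it is the main point.
In a term containing several derivatives, we keep as velocity the direction of
smallest variance. The other derivatives, for which more Gaussian noise is
available, are integrated by parts. This imitates Bony's
paraproduct~\cite{bony}.

\begin{proof}
Implied constants depend only on $q$ and $\Delta$. Using the scalar product
associated with $\norm\cdot$, write $\ell_k=\scal{u_k,\cdot}$, so that
$\norm{u_k}\le1$. Let $\sfC$ be the covariance operator of $Z^0$. The operator
$\sfC_0=\sum_b\E(\xi_b\otimes T_b)$ is symmetric, and
$\tau(\ell_k)=\norm{\sfC^{-1/2}(\sfC-\sfC_0)u_k}$. By~\eqref{eq:hyp},
\begin{equation}\label{eq:quad}
\sum_b\E\big(\scal{u,\xi_b}^2+\scal{u,T_b}^2\big)\ll\scal{u,\sfC u}\qquad(u\in E).
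\end{equation}
Let $P_0$ be the spectral projection of $\sfC$ for $(0,1]$ and, for $l\ge1$,
let $P_l$ be the one for $(4^{l-1},4^l]$. We write $P_{\ge l}$ and $P_{>l}$
for the corresponding sums of projections. Since
$\norm{P_lu_k}\le\min(1,2^{1-l}\sigma(\ell_k))$ for $l\ge1$,
\begin{equation}\label{eq:levels}
\sum_l(1+l)\norm{P_lu_k}\ll a_k .
\end{equation}

\emph{First step: a velocity for the interpolation.} Let $G$ be a standard
Gaussian vector of $E$, and take $G$, $Z^0$ and $((\xi_b),\Xi)$ independent.
For $\theta\in[0,\pi/2]$, put $s=\sin\theta$, $c=\cos\theta$ and
\[
W_\theta=cS+sZ^0+G=cS+\Gamma^{1/2}g,\qquad\Gamma=s^2\sfC+I .
\]
Here $g$ is standard Gaussian and independent of $((\xi_b),\Xi)$. We denote by
$\E_g$ the integration in $g$ alone, and we put $\E_\xi=\E(\cdot\mid g)$.

Let $f(w,\Xi)$ be smooth and compactly supported in both variables.
Derivatives are taken in $w$, and we omit $\Xi$ and $\theta$ from the
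notation. Gaussian integration by parts gives
\[
\frac{\mathrm d}{\mathrm d\theta}\E f(W)=-s\sum_b\E\,Df(W)[\xi_b]+sc\,\E\tr(\sfC D^2f(W)).
\]
By Taylor's formula,
\begin{multline*}
Df(W)[\xi_b]=Df(W-cT_b)[\xi_b]+c\,D^2f(W)[\xi_b,T_b]\\
-c^2\int_0^1(1-a)\,D^3f(W-acT_b)[\xi_b,T_b,T_b]\dd a .
\end{multline*}
In the expectation of the first term on the right, $\xi_b$ can be replaced by
$m_b$.

Write $\tilde y=\Gamma^{-1/2}y$ and
$\calE_h=\exp(\scal{\tilde h,g}-\norm{\tilde h}^2/2)$. Then
$\E_gF(W+h)=\E_g(F(W)\calE_h)$ for bounded $F$. The first two derivatives of
$\calE_h$ with respect to $h$ are
\[
\calE_h[y]=\scal{\tilde y,g-\tilde h}\,\calE_h,\qquad
\calE_h[y,z]=\big(\scal{\tilde y,g-\tilde h}\scal{\tilde z,g-\tilde h}
-\scal{\tilde y,\tilde z}\big)\calE_h .
\]
They have mean zero in $g$. If $\norm h\le1$, their norms in $L^{2q}(g)$ are
$\ll\norm{\tilde y}$ and $\ll\norm{\tilde y}\norm{\tilde z}$ respectively.
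Note that
\begin{equation}\label{eq:lambda}
\norm{\Gamma^{-1/2}P_{\ge l}}\ll\lambda_l^{-1},\qquad\text{where }\lambda_l=1+s2^l .
\end{equation}
Decompose each argument of $D^2f$ or $D^3f$ along the $P_l$, and single out
the first argument whose index $l$ is minimal. For fixed vectors, this gives
\begin{align*}
\E_gD^2f(W)[y_1,y_2]&=\E_gDf(W)[H(y_1,y_2)],\\
\E_gD^3f(W+h)[y_1,y_2,y_3]&=\E_gDf(W)[H_h(y_1,y_2,y_3)],
\end{align*}
where
\begin{align*}
H(y_1,y_2)&=\sum_l\big(\calE_0[P_{\ge l}y_2]\,P_ly_1+\calE_0[P_{>l}y_1]\,P_ly_2\big),\\
H_h(y_1,y_2,y_3)&=\sum_l\big(\calE_h[P_{\ge l}y_2,P_{\ge l}y_3]\,P_ly_1
+\calE_h[P_{>l}y_1,P_{\ge l}y_3]\,P_ly_2\\
&\hspace{5.5cm}+\calE_h[P_{>l}y_1,P_{>l}y_2]\,P_ly_3\big).
\end{align*}
Put $A_b=-cH(\xi_b,T_b)$ and
$B_b=c^2\int_0^1(1-a)H_{-acT_b}(\xi_b,T_b,T_b)\dd a$. Applying the identity
for $D^2f$ to an independent copy of $(\xi_b,T_b)$, we see that
$\sum_b\E\,Df(W)[\E_\xi A_b]=-c\,\E\tr(\sfC_0D^2f(W))$. Altogether,
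\begin{equation}\label{eq:continuity}
\frac{\mathrm d}{\mathrm d\theta}\E f(W)=\E\,Df(W)[\Phi_1+\Phi_2+\Phi_3+\Phi_4],
\end{equation}
with
\begin{align*}
\Phi_1&=-s\sum_b\calE_{-cT_b}\,m_b,&
\Phi_2&=sc\,(\sfC-\sfC_0)\Gamma^{-1/2}g,\\
\Phi_3&=s\sum_b\E_\xi B_b,&
\Phi_4&=s\sum_b\big(A_b+B_b-\E_\xi(A_b+B_b)\big).
\end{align*}

\emph{Second step: controlling $\Phi_1$, $\Phi_2$ and $\Phi_3$.} Since
$\E_g\calE_h=1$ and $\Gamma\ge s^2\sfC$,
\begin{equation}\label{eq:Phi12}
\E\,\calN(\Phi_1)\le s\sum_b\E\,\calN(m_b),\qquad\norm{\ell_k(\Phi_2)}_q\ll\tau(\ell_k).
\end{equation}
Up to the factor $sc^2$ and the integration in $a$, $\ell_k(\Phi_3)$ is a sum
over $l$ of three functions of the form
\[
F(g)=\sum_b\E_\xi\big(\scal{P_lu_k,y_b}\,\calE_{h_b}[z_b,z_b']\big).
\]
Here $h_b=-acT_b$, the vector $y_b$ is $\xi_b$ or $T_b$, and each of $z_b$,
$z'_b$ is the image of $\xi_b$ or $T_b$ under $P_{\ge l}$ or $P_{>l}$. The
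function $F$ has mean zero. The derivative of $\calE_h[z,z']$ with respect to
$g$, along a unit vector $w$, is
\[
\scal{w,\tilde z}\,\calE_h[z']+\scal{w,\tilde z'}\,\calE_h[z]+\scal{w,\tilde h}\,\calE_h[z,z'] .
\]
By~\eqref{eq:quad} and $\Gamma\ge s^2\sfC$, we have
$\sum_b\E(\scal{w,\tilde z_b}^2+\scal{w,\tilde z'_b}^2+\scal{w,\tilde h_b}^2)\ll s^{-2}$,
uniformly in $w$. The Cauchy--Schwarz inequality therefore gives
\[
\norm{\nabla F(g)}^2\ll s^{-2}\sum_b\E_\xi\Big(\scal{P_lu_k,y_b}^2
\big(\calE_{h_b}[z_b]^2+\calE_{h_b}[z'_b]^2+\calE_{h_b}[z_b,z'_b]^2\big)\Big).
\]
By Minkowski's inequality, \eqref{eq:quad} and~\eqref{eq:lambda}, the
$L^{q/2}(g)$ norm of the right hand side is
$\ll s^{-2}\lambda_l^{-2}4^l\norm{P_lu_k}^2$. The Gaussian Poincar\'e
inequality $\E\abs{F-\E F}^q\ll\E\norm{\nabla F}^q$, whose constant depends
only on $q$ (see~\cite[Chapter~2]{pisier}), yields
$\norm{\ell_k(\Phi_3)}_q\ll\sum_l2^l\lambda_l^{-1}\norm{P_lu_k}$. As
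$\int_0^{\pi/2}2^l\lambda_l^{-1}\dd\theta\ll1+l$, we deduce
from~\eqref{eq:levels} that
\begin{equation}\label{eq:Phi3}
\int_0^{\pi/2}\norm{\ell_k(\Phi_3)}_q\dd\theta\ll a_k .
\end{equation}

\emph{Third step: controlling $\Phi_4$.} We can write
\[
A_b+B_b=\sum_l(\psi_{b,l}P_l\xi_b+\psi'_{b,l}P_lT_b).
\]
Each coefficient $\psi\in\{\psi_{b,l},\psi'_{b,l}\}$ is a real function of
$(\xi_b,T_b,g)$ with $\E_g\abs{\lambda_l\psi}^{2q}\ll\delta_b^{2q}$. Let $F_b$
be the same sum, with each $\psi$ replaced by
$\psi\un_{\abs{\lambda_l\psi}\le1}$. The $P_l$ are orthogonal and
$\lambda_l\ge1$, so that
\[
\norm{F_b}\le2,\qquad\E\norm{A_b+B_b-F_b}^2\ll\delta_b^{2q}.
\]
For every value of $g$, \eqref{eq:quad} gives
\[
\Big(\sum_b\E_\xi\,\ell_k(sF_b)^2\Big)^{1/2}\ll\sum_l\frac{s2^l}{\lambda_l}\norm{P_lu_k}
\le\sum_l\norm{P_lu_k}\ll\log(e+\sigma(\ell_k)).
\]
We fix $g$ and apply Lemma~\ref{lem:dev} to
$\phi_{b,k}=s\,\ell_k(F_b-\E_\xi F_b)$, with $A=4$ and $v_k\ll a_k$. Since
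$\Psi_t$ is $1$-Lipschitz, we obtain, if $t_k\ge Ca_k$ with $C$ large enough,
\begin{equation}\label{eq:Phi4}
\E\,\Psi_{t/\pi}(\Phi_4)\ll\sum_b(\alpha_b+\delta_b^q)+\sum_kt_k^{1-q}.
\end{equation}

\emph{Fourth step: construction of $Z$.} Let
$v^{(j)}_\theta(W_\theta,\Xi)=\E(\Phi_j\mid W_\theta,\Xi)$, where $v^{(j)}$ is
Borel in all its variables, and let $v=\sum_{j=1}^4v^{(j)}$. The laws of
$(W_\theta,\Xi)$ depend continuously on $\theta$. By~\eqref{eq:continuity},
they solve the continuity equation with velocity $(v_\theta,0)$, and
$\int\E\norm{v_\theta(W_\theta,\Xi)}^2\dd\theta<\infty$. Under these
conditions, the superposition principle~\cite[Theorem~8.2.1]{AGS} states that
they are the marginal laws of a random absolutely continuous integral curve of
this velocity. The second component of the curve is constant.

We draw this curve $(w_\theta,\Xi)$ conditionally on its starting point being
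$(S+G,\Xi)$. Its endpoint is distributed as $(Z^0+G,\Xi)$. We can therefore
write $w_{\pi/2}=Z+G'$, where $(Z,G')$ is distributed as $(Z^0,G)$ and is
independent of $\Xi$. Put
$I_j=\int_0^{\pi/2}v^{(j)}_\theta(w_\theta,\Xi)\dd\theta$ and $V=-I_1$. Then
\[
S-Z-V=U-I_4,\qquad\text{where }U=G'-G-I_2-I_3 .
\]
As $(w_\theta,\Xi)$ is distributed as $(W_\theta,\Xi)$, Jensen's inequality
transfers the bounds on the $\Phi_j$ to the $I_j$. From~\eqref{eq:Phi12}
and~\eqref{eq:Phi3} we get~\eqref{eq:V}, as well as
$\norm{\ell_k(U)}_q\ll a_k$. The latter implies
$\E\Psi_{t/2}(U)\ll\sum_ka_k^qt_k^{1-q}$. By convexity,
$\E\Psi_{t/2}(I_4)\le\int_0^{\pi/2}\E\Psi_{t/\pi}(\Phi_4)\dd\theta$. Together
with~\eqref{eq:Phi4}, this proves~\eqref{eq:U}.
\end{proof}

\section{Upper bounds for rectangular sums}\label{sec:upper}

In this section $X$ satisfies $\Mp$, and implied constants depend on $d$, $p$,
$K$, $r_0$ and $\kappa$. We denote by $\abs y_1$ and $\abs y_2$ the $\ell^1$
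and $\ell^2$ norms of a field. A box is \emph{dyadic} if it is a product of
intervals of the form $\{m2^l+1,\dots,(m+1)2^l\}$. A dyadic cube of side $2^j$
contains at most $2^{(j+1)d}$ dyadic boxes. Each of its points belongs to
$(j+1)^d$ of them, and each box inside it is a disjoint union of at most
$2^d(j+1)^d$ of them.

\subsection{Covariances and sums inside one block}

The assumption $r_{k+d}\le2r_k$ implies $r_k^d\ll2^k$. Put
$\gamma(i,i')=\cov(X_i,X_{i'})$ and $\bar\gamma(h)=\sup_i\abs{\gamma(i,i+h)}$.

\begin{lemma}\label{lem:cov}
The $X_i$ are square integrable and $\sum_h\bar\gamma(h)\ll1$. For
$\abs{k-k'}\le d$ and all $i,i'$,
\[
\abs[\big]{\gamma(i,i')-\E X_i^{(k)}X_{i'}^{(k')}}\ll r_k^{-d}2^{k(2-p)},\qquad
\sum_{\abs h\ge3r_k}\bar\gamma(h)\ll2^{k(2-p)} .
\]
\end{lemma}

\begin{proof}
The difference $X_i^{(k+1)}-X_i^{(k)}$ is $\ll2^{k(1-p)}$ in $L^1$ and
$\ll2^kr_k^{-d}$ in $L^\infty$. Hence $X^{(k)}_i$ converges to $X_i$ in $L^2$.
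For the same reason, $\E X_i^{(k+l)}X_{i'}^{(k'+l)}$ changes by
$O(r_k^{-d}2^{(k+l)(2-p)})$ when $l$ increases by one. Summing over $l\ge0$
gives the first displayed bound, and $\bar\gamma\ll1$.

If $\abs h\ge3r_l$, then
$\abs{\E X_i^{(l)}X_{i+h}^{(l)}}\ll4^lr_l^{-2d}\alpha(r_l)$
by~\eqref{eq:DP}. Thus $\bar\gamma(h)\ll r_l^{-d}2^{l(2-p)}$. In particular
$\bar\gamma(h)=0$ if $\abs h\ge3r_l$ for all $l$. We conclude by summing over
$3r_l\le\abs h<3r_{l+1}$, and then over $l\ge k$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $b$ be a dyadic cube of side $r_k$, and let $x=2^k$. For fixed
$a\in(0,1/4]$,
\[
\p\big(S_b^*(X^{(k)})>x^{1-a}\big)\ll r_k^d\,x^{-p+2pa},\qquad
\E S_b^*(X^{(k)})\ll x^{4/5},
\]
where the first constant also depends on $a$.
\end{lemma}

\begin{proof}
We may assume that $x$ is large. Let $k'=\lceil(1-2a)k\rceil$ and $y=2^{k'}$.
By Markov's inequality, $\sum_{i\in b}\abs{X^{(k)}_i-X_i^{(k')}}\le y$ outside
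an event of probability $\ll r_k^dy^{-p}$.

Divide $b$ into cubes $b'$ of side $r_{k'}$, and sort them into $4^d$ classes
according to their position modulo $4$. With $L=(1+\log_2r_k)^d$, let
$\phi_{b',R}=S_{R\cap b'}(X^{(k')})/(Ly)$, where $R$ ranges over the dyadic
boxes in $b$. These vectors have norm at most $K$, and their mixing
coefficients add up to at most $r_k^d\varepsilon_{k'}$. Lemma~\ref{lem:cov}
gives $\var S_{R\cap b'}(X^{(k')})\ll r_{k'}^d$, so that
$v_R\ll r_k^d/y^2\ll1$. We apply Lemma~\ref{lem:dev} with $t_R=x^{a/2}$.
Outside an event of probability $\ll r_k^dy^{-p}$, we get
$S_b^*(X^{(k')})\ll L^2yx^{a/2}=o(x^{1-a})$. This proves the first bound.

Since $S^*_b(X^{(k)})\le Kx$, the choice $a=1/5$ gives
$\E S^*_b(X^{(k)})\ll x^{4/5}+x^{2-3p/5}\ll x^{4/5}$.
\end{proof}

\subsection{A coupling at several scales}

The interaction between two adjacent cubes of side $N$ can be of order
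$N^{(d-1)/2}$, which may exceed the error allowed in~\eqref{eq:as}. For this
reason we treat all the scales in a single construction. Fix
\[
\zeta=\frac{\min(1,p-2)}{10d},\qquad\eta=\frac{\zeta}{3p}.
\]
Let $j_0\le J$ be integers. Put $Q_j=\Lambda_{2^j}$ and $n_j=2^{jd}$, and
divide $Q_J$ into the sets $A_{j_0}=Q_{j_0}$ and $A_j=Q_j\setminus Q_{j-1}$,
$j_0<j\le J$. Given integers $k_j$, write
\[
x_j=2^{k_j},\qquad\rho_j=r_{k_j},\qquad\pi_j=n_j(\varepsilon_{k_j}+x_j^{-p-\eta}).
\]

\begin{proposition}\label{prop:scales}
Assume $\Mp$ and $\ND$. There is a constant $C$, independent of $j_0$, $J$ and
$(k_j)$, with the following property. Suppose that, for all relevant $j$,
\begin{equation}\label{eq:admissible}
x_j\ge C,\qquad n_j\le x_j^{p+\eta},\qquad\rho_j\le2^{j-10},\qquad\abs{k_{j+1}-k_j}\le d .
\end{equation}
Then there are a Gaussian version $Z$ of $X$ and a random variable
$\Theta\ge0$ such that
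\[
\E\Theta\le C\sum_{j=j_0}^J\pi_j,\qquad
\p\big(S^*_{A_j}(X-Z)>(C+\Theta)x_j\big)\le C\pi_j\quad(j_0\le j\le J).
\]
\end{proposition}

Let us outline the argument for a single scale $x$. As
in~\cite{rio_book,DGM}, we use blocks on which the sums cannot exceed a
multiple of $x$. Very few of them carry a sum larger than $x^{1-\eta}$.
Together with their neighbors, they form a sparse field $\Xi$. The rest of the
field is coupled by Proposition~\ref{prop:coupling}, the factor $x^{-\eta}$
absorbing all the logarithms. We then spread $\Xi$ over large cells, which
changes each rectangular sum by $O(x)$ only. The result is small in $\ell^2$,
and the Gaussian field is independent of it. It can thus be added to the
Gaussian field at a small cost in total variation.

\begin{proof}
It suffices to construct $Z$ on $Q_J$, since it can then be extended with the
appropriate conditional law. We often use that $x_j$ is large and that
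$j\ll\log x_j$.

\smallskip
\emph{First step: blocks.} Divide each $A_j$ into dyadic cubes of side
$\rho_j$, called blocks. Let $\rho(b)$ be the side of the block $b$, let
$b^{+t}$ be the set of sites at distance at most $t\rho(b)$ from $b$, and put
\[
D(b,b')=\dist(b,b')/\max(\rho(b),\rho(b')).
\]
If $b\subset A_j$ and $b'\subset A_{j'}$ with $\abs{j-j'}\ge2$, then
$D(b,b')\ge256$ by~\eqref{eq:admissible}. So, if $D(b,b')<256$, the sides of
$b$ and $b'$ differ by a factor at most $2$, and the corresponding $x_j$ by a
factor at most $2^d$. For a given $b$, there are $O(1)$ such blocks $b'$.

Let $Y_i=X_i^{(k_j)}$ for $i\in A_j$. Then $\abs{Y\un_b}_1\le Kx_j$ for
$b\subset A_j$, and
\begin{equation}\label{eq:XY}
\p\big(\abs{(X-Y)\un_{A_j}}_1>x_j\big)\le\pi_j,\qquad
\sum_{b\subset A_j}\alpha(\rho_j)\le\pi_j .
\end{equation}
A block $b\subset A_j$ is \emph{bad} if $S_b^*(Y)>x_j^{1-\eta}$. It is
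\emph{marked} if $D(b,b')<3$ for some bad block $b'$. By
Lemma~\ref{lem:block},
\begin{equation}\label{eq:marked}
\p(b\text{ is marked})\ll\rho_j^d\,x_j^{-p+2p\eta}.
\end{equation}
Let $\Xi$ be the field equal to $Y$ on the marked blocks and to $0$ elsewhere.
Put
\[
\xi_b=(Y-\Xi+\E\Xi)\un_b,\qquad S=\sum_b\xi_b=Y-\Xi+\E\Xi .
\]
The fields $\xi_b$ and $\Xi\un_b$ are $\calF_{b^{+10}}$-measurable. We declare
that $b\sim b'$ if $D(b,b')<21$. Then $T_b$ is $\calF_{b^{+64}}$-measurable,
and $b^{+64}$ is a cube of side $129\rho(b)$. Divide the blocks into $O(1)$
classes, in such a way that $D(b,b')\ge129$ for distinct blocks of the same
class. With the notation of Section~\ref{sec:coupling}, this ensures that
$\alpha_b\le\alpha(\rho(b))$.

\smallskip
\emph{Second step: coupling $S$.} We apply Proposition~\ref{prop:coupling} in
$E=\R^{Q_J}$, with $Z^0$ of covariance $\gamma$ and with the linear forms
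\[
\ell_{j,R}(y)=x_j^{-1+\eta/4}S_{R\cap A_j}(y),\qquad
j_0\le j\le J,\quad R\text{ a dyadic box in }Q_j .
\]
If $b\subset A_j$ is not bad, then
\[
\norm{Y\un_b}^2\le x_j^{-2+\eta/2}\,S_b^*(Y)\,(j+1)^d\abs{Y\un_b}_1\le K(j+1)^dx_j^{-\eta/2}.
\]
So the first part of~\eqref{eq:hyp} holds with $\delta_b=x_j^{-\eta/5}$.

For $i\in b\subset A_j$ and $i'\in b'\sim b$, Lemma~\ref{lem:cov},
\eqref{eq:marked} and the bound $\abs{Y_i}+\abs{Y_{i'}}\ll x_j\rho_j^{-d}$
give
\begin{equation}\label{eq:covxi}
\abs{\gamma(i,i')-\E\,\xi_{b,i}\xi_{b',i'}}\ll\rho_j^{-d}x_j^{2-p+2p\eta}.
\end{equation}
The exponent of $x_j$ is negative. For $\ell(y)=\sum w_iy_i$, it follows that
$\sum_b\E\,\ell(\xi_b)^2\ll\abs w_2^2\le\kappa^{-1}\sigma(\ell)^2$. This is
the second part of~\eqref{eq:hyp}.

Consider next the bilinear form which defines $\tau$. If $i\in A_j$, its
coefficient of index $(i,i+h)$ is bounded, thanks to~\eqref{eq:covxi}, by a
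multiple of
\[
\rho_j^{-d}x_j^{2-p+2p\eta}\un_{\abs h\le64\rho_j}+\bar\gamma(h)\un_{\abs h\ge3\rho_j}.
\]
The sum of this expression over $h$ is $\ll x_j^{2-p+2p\eta}$. By the
Cauchy--Schwarz inequality and $\ND$,
\[
\tau(\ell_{j,R})\ll x_j^{-1+\eta/4}\,x_j^{2-p+2p\eta}\sqrt{n_j}\le x_j^{1-p/2+\zeta}\le1 .
\]
As $\sigma(\ell_{j,R})\ll\sqrt{n_j}$, we conclude that
$a_{j,R}\ll(\log x_j)^2$.

Let $Z$ and $V$ be given by Proposition~\ref{prop:coupling}, and let
$\Theta_1=\Psi_t(S-Z-V)$ with $t_{j,R}=x_j^{\eta/8}$. For $q$ large enough in
terms of $p$ and $\eta$, \eqref{eq:U} and~\eqref{eq:XY} give
$\E\Theta_1\ll\sum\pi_j$. Splitting boxes into dyadic boxes, we get
\begin{equation}\label{eq:bulk}
S^*_{A_j}(S-Z-V)\le2^d(j+1)^dx_j^{1-\eta/4}(x_j^{\eta/8}+\Theta_1)\le(1+\Theta_1)x_j .
\end{equation}

\smallskip
\emph{Third step: controlling $V$.} We use the norm
$\calN(y)=\sum_jS^*_{A_j}(y)/x_j$. Fix $b\subset A_j$. There is a linear form
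$\varphi(\Xi,S-T_b)$ of dual norm at most $1$, measurable in its arguments,
whose value at $m_b$ is $\calN(m_b)$. Let $\Xi^b$ be obtained from $\Xi$ by
erasing the blocks $b'\sim b$, and let $\Omega_b$ be the event that one of
these blocks is marked. Since $\Xi=\Xi^b$ outside $\Omega_b$,
\[
\E\,\calN(m_b)=\E\,\varphi(\Xi,S-T_b)[\xi_b]
\le\E\,\varphi(\Xi^b,S-T_b)[\xi_b]+2\,\E\big(\calN(\xi_b)\un_{\Omega_b}\big).
\]
The pair $(\Xi^b,S-T_b)$ depends only on sites at distance at least $\rho_j$
from $b^{+10}$, and the coefficients of $\varphi$ on $b$ are at most $1/x_j$
in absolute value. Applying~\eqref{eq:DP} at each site of $b$, we find that
the first term is $\ll\alpha(\rho_j)$.

For the second term, note that
$x_j\calN(\xi_b)\le S_b^*(Y)\un_{b\text{ unmarked}}+\E S_b^*(Y)$. If
$\Omega_b$ occurs and $b$ is unmarked, there is a bad block $b''$ with
$3\le D(b,b'')\le64$. For each block $b''$ in this range, \eqref{eq:DP} gives
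\[
\E\big(S_b^*(Y)\un_{b''\text{ bad}}\big)\le\E S_b^*(Y)\,\p(b''\text{ is bad})
+10Kx_j\alpha(\rho_j).
\]
By Lemma~\ref{lem:block} and~\eqref{eq:marked}, we obtain
$\E\,\calN(m_b)\ll\alpha(\rho_j)+\rho_j^dx_j^{-1/5-p+2p\eta}$. The last
exponent is smaller than $-p-\eta$. Hence $\Theta_2=\calN(V)$ satisfies
\begin{equation}\label{eq:Theta2}
\E\Theta_2\ll\sum_j\pi_j,\qquad S^*_{A_j}(V)\le\Theta_2x_j .
\end{equation}

\smallskip
\emph{Fourth step: spreading $\Xi$.} Fix $j$, and write $x=x_j$, $n=n_j$ and
$\Xi_j=\Xi\un_{A_j}$. We shall construct a field $h_j$, which is a function of
$\Xi$ and is supported in $A_j$, such that
\begin{equation}\label{eq:h}
\p\big(S^*_{A_j}(\Xi_j-\E\Xi_j-h_j)>C_1x\big)\ll\pi_j,\qquad\E\abs{h_j}_2\ll\pi_j ,
\end{equation}
for some constant $C_1$.

We start by counting marked blocks. For an indicator $I$ and a $\sigma$-field
$\mathcal A$, one has
$\E\abs{\E(I\mid\mathcal A)-\E I}=2\alpha(\sigma(I),\mathcal A)$. Within one
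class, the joint law of the variables $\un_{b\text{ marked}}$,
$b\subset A_j$, is therefore at total variation distance at most $2\pi_j$ from
the product of its marginals. By~\eqref{eq:marked}, a union of blocks with at
most $x^{p-\zeta}$ sites contains on average $O(x^{-p\eta})$ marked blocks.
Moreover, a sum of independent indicators with mean $\nu$ is at least $l$ with
probability at most $\nu^l$. Consequently there is a constant $C_2$ such that,
given $M$ such unions in $A_j$,
\begin{equation}\label{eq:count}
\p(\text{one of them contains more than $C_2$ marked blocks})\ll\pi_j+Mx^{-p-1}.
\end{equation}
We also have, by~\eqref{eq:marked},
\begin{equation}\label{eq:meanXi}
\E\abs{\Xi_i}\ll x^{1-p+2p\eta}\qquad\text{at every site }i\in A_j .
\end{equation}

If $n\le x^{p-\zeta}$, we take $h_j=0$. Then~\eqref{eq:meanXi} gives
$\abs{\E\Xi_j}_1\ll x$, and~\eqref{eq:h} follows from~\eqref{eq:count} applied
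to $A_j$ itself.

Assume now that $n>x^{p-\zeta}$. Let $m$ be the power of two in
$[x^{2\zeta},2x^{2\zeta})$. In each direction, cut $Q_j$ into $m$ slabs of
equal width. This produces $m^d$ cubic cells. Since $(2d+1)\zeta<1$ and
$\rho_j^d\ll x$, the cells are larger than the blocks of $A_j$. So $A_j$ is a
union of cells, each of which is a union of blocks. Let $\Pi$ be the operator
which averages a field on each cell, and put
\[
h_j=\Pi\Xi_j-\E\Xi_j .
\]
The field $\Xi_j-\Pi\Xi_j$ has sum zero on each cell, and the cells which are
only partly covered by a given box lie in at most $2d$ slabs. Each slab has
$n/m\le x^{p-\zeta}$ sites. Applying~\eqref{eq:count} to the intersections of
$A_j$ with the $dm$ slabs, we get $S^*_{A_j}(\Xi_j-\Pi\Xi_j)\le4dC_2Kx$
outside an event of probability $\ll\pi_j$. Next,
$\abs{\Pi y}_2\le(m^d/n)^{1/2}\abs y_1$ for any $y$. By~\eqref{eq:meanXi} and
the inequality $(d+3)\zeta\le p/2-1$,
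\[
\E\abs{h_j}_2\ll m^{d/2}\sqrt n\,x^{1-p+2p\eta}\ll x^{1-p/2+(d+1)\zeta}
\le x^{-2\zeta}\le nx^{-p-\eta}.
\]
This proves~\eqref{eq:h}.

\smallskip
\emph{Fifth step: absorbing $h_j$ into the Gaussian field.} Let $h\ne0$ be a
fixed vector, and let $a=\abs{\gamma^{-1/2}h}_2\le\kappa^{-1/2}\abs h_2$,
where $\gamma$ is viewed as a matrix indexed by $Q_J$. We can write
$Z=Z^\perp+gh/a$, where $g$ is a standard real Gaussian variable independent
of $Z^\perp$. Using $g$ and independent randomness, construct a standard
Gaussian variable $g'$ maximally coupled with $g+a$, and put
$\vartheta=(g'-g)/a$. Then $Z+\vartheta h$ has the same law as $Z$, and
$\p(\vartheta\ne1)\le a$.

Since $Z$ is independent of $\Xi$, we can perform this operation conditionally
on $\Xi$, successively with $h_{j_0},\dots,h_J$ (taking $\vartheta_j=1$ when
$h_j=0$). We obtain a Gaussian version $Z'=Z+\sum_j\vartheta_jh_j$ with
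$\p(\vartheta_j\ne1)\ll\pi_j$. If $\vartheta_j=1$, then on $A_j$ we have
\[
X-Z'=(X-Y)+(S-Z-V)+V+(\Xi_j-\E\Xi_j-h_j).
\]
These four terms are controlled by~\eqref{eq:XY}, \eqref{eq:bulk},
\eqref{eq:Theta2} and~\eqref{eq:h}. The proposition follows, for $Z'$ and
$\Theta=\Theta_1+\Theta_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Item (1)]
The assumptions are invariant under translation. After enlarging $\Lambda$, we
may assume that $\Lambda=Q_j$. It suffices to bound the probability that
$S^*_\Lambda(X-Z)$ exceeds a fixed multiple of $x$, for $x=2^k$. We may also
assume that $x$ is large and that $n\le x^p$, as the bound is trivial
otherwise.

If $r_k\le2^{j-10}$, we apply Proposition~\ref{prop:scales} with $j_0=J=j$ and
$k_j=k$. We conclude since $\pi_j\ll nx^{-p}$ and $\p(\Theta>1)\le\E\Theta$.

If $r_k>2^{j-10}$, then $n\ll r_k^d\ll x$. Hence
$S_\Lambda^*(X^{(k)})\ll x$, while
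$\p(S^*_\Lambda(X-X^{(k)})>x)\le n\varepsilon_k$. For any Gaussian version,
Lemma~\ref{lem:cov} gives
$\p(S_\Lambda^*(Z)>x)\le2n^2\exp(-x^2/(Cn))\ll x^{-p}$. This settles the
remaining case.
\end{proof}

\begin{proof}[Proof of Item (2)]
By $\Mplus$, the series $\sum_jn_j\varepsilon_{\lfloor jd/p\rfloor-a}$
converges for every fixed integer $a$. By a diagonal argument, there are
integers $a_j\to\infty$, with $a_{j+1}-a_j\in\{0,1\}$ and $a_j=o(j)$, such
that $k_j=\lfloor jd/p\rfloor-a_j$ satisfies
$\sum_jn_j\varepsilon_{k_j}<\infty$. Then $x_j=o(n_j^{1/p})$ and
$\sum_j\pi_j<\infty$. Moreover, \eqref{eq:admissible} holds for $j\ge j_0$ if
$j_0$ is large enough.

For each $J$, Proposition~\ref{prop:scales} provides a coupling of $X$ and $Z$
such that, for $j_0\le j_1\le j_2\le J$ and $t>0$,
\[
\p\Big(\max_{j_1\le j\le j_2}S^*_{A_j}(X-Z)/x_j>C+t\Big)
\le\frac Ct\sum_{j\ge j_0}\pi_j+C\sum_{j\ge j_1}\pi_j .
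\]
These couplings have fixed marginals, so a subsequence converges weakly for
the product topology. The event above is open. The inequality therefore holds
for the limit coupling, for all $j_1$, $j_2$ and $t$. Letting $j_2$, then $t$
and $j_1$, tend to infinity, we find that $S^*_{A_j}(X-Z)=O(x_j)$ almost
surely. Finally,
$S^*_{Q_J}(X-Z)\le\sum_{j=j_0}^JS^*_{A_j}(X-Z)=o(n_J^{1/p})$, which
gives~\eqref{eq:as}.
\end{proof}

\subsection{The corollaries and the quantile condition}\label{sec:cor}

Let $\omega$ be an i.i.d.\ field independent of $\calF_{\Z^d}$, and let $U_i$
be uniformly bounded centered functions of $(\omega_{i'})_{\abs{i'-i}\le1}$.
Replacing $\calF_i$ by $\calF_i\vee\sigma(\omega_i)$ does not change
$\alpha(r)$. Since $r_k^d\ll2^k$, the field $X+U$ inherits $\Mp$ or $\Mplus$
from $X$. We use three choices of $U$ for which $X+U$ satisfies $\ND$. Below,
the variables $\omega_i$ and $\omega^l_i$ are independent symmetric signs.

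\begin{proof}[Proof of Corollary~\ref{cor:FN}]
Apply Item (1) to $X+\omega$. If $y$ is $\omega$ or the resulting Gaussian
field, then $S_R(y)-S_{R'}(y)$ is subgaussian, with variance factor
$\ll\#(R\mathbin\triangle R')$. The classical chaining bound for boxes gives
$\p(S^*_\Lambda(y)\ge x)\le C\exp(-x^2/(Cn))$, and the result follows.
\end{proof}

\begin{proof}[Proof of the claim in Remark~\ref{rem:N}]
Take $U=\partial\omega$, where
$(\partial\omega)_i=\sum_{e\in\{0,1\}^d}(-1)^{e_1+\dots+e_d}\omega_{i-e}$.
Its spectral density $\prod_l(2-2\cos\theta_l)$ vanishes only on the
coordinate hyperplanes, so $X+U$ satisfies $\ND$. A Gaussian version of $X+U$
can be written as $Z+\partial g$, where $Z$ is a Gaussian version of $X$ and
the $g_i$ are independent standard Gaussian variables. The sum of
$\partial(\omega-g)$ over a box reduces to $2^d$ terms $\pm(\omega_i-g_i)$.
Their maximum is negligible in both~\eqref{eq:main} and~\eqref{eq:as}.
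\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sheet}]
Take $U_i=\sum_{l=1}^d(\omega^l_i-\omega^l_{i-e_l})$, where $(e_l)$ is the
canonical basis. Its spectral density vanishes only at $0$. By Hoeffding's
inequality, $S^*_{\Lambda_N}(U)=O(N^{(d-1)/2}\sqrt{\log N})$ almost surely. We
may thus replace $X$ by $X+U$, which leaves $\sigma$ unchanged, and apply
Item~(2).

Let $f$ be the spectral density, so that $f(0)=\sigma^2$. Write $Z$ as the
image of a white noise $W$ under the Fourier multiplier $\sqrt f$. Since
$\abs{\sqrt f-\sigma}\le\abs{f-\sigma^2}/\sigma$, we have, for every box
$R\subset\Lambda_N$,
\[
\sigma\norm{S_R(Z-\sigma W)}_2\le\sum_h\bar\gamma(h)\abs{\un_{R+h}-\un_R}_2
\ll N^{(d-1)/2}\sum_h\bar\gamma(h)\min(\abs h,N)^{1/2}.
\]
By Lemma~\ref{lem:cov}, $\sum_{\abs h\ge t}\bar\gamma(h)\ll t^{-d(p-2)}$. So
the right hand side is $O(N^{(d-1)/2})$ if $d(p-2)>1/2$. Otherwise it is
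$O(N^{d/2-d(p-2)}\log N)$, and $d/2-d(p-2)<d/p$. A union bound over the boxes
and the Borel--Cantelli lemma conclude the proof.
\end{proof}

\begin{proof}[Proof that~\eqref{eq:quantile} implies $\Mplus$]
We may assume that $X\ne0$. Put $\nu(u)=\bar\alpha^{-1}(u)^d$ and
\[
M(x)=\sup_{0<u<1}\min\big(\sfQ(u),x/\nu(u)\big),\qquad
I(x)=\int_0^1\sfQ\,\un_{\nu\sfQ>x}\dd u .
\]
Both $M(x)$ and $x/M(x)\ge1$ are nondecreasing. For $x=2^k$ and $M=M(x)$, let
$r_k$ be the smallest power of two with $r_k^d\ge x/M$. Then
$r_k\le r_{k+1}$ and $r_{k+d}\le2r_k$. Let $X_i^{(k)}$ be obtained by
centering $\max(-M,\min(X_i,M))$. It is bounded by $2^{d+1}xr_k^{-d}$.

If $\sfQ(u)>M$, then $x/\nu(u)\le M<\sfQ(u)$. Hence
$\E(\abs{X_i}-M)_+\le I(x)$. If $u<\bar\alpha(r_k)$, then $x/\nu(u)<M$. This
forces $\sfQ(u)\ge M$: otherwise, by monotonicity, the supremum defining $M$
would be at most $\max(\sfQ(u),x/\nu(u))<M$. Hence
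$M\bar\alpha(r_k)\le I(x)$. Altogether $\varepsilon_k\le3I(x)/x$, and
$\sum_k2^{k(p-1)}I(2^k)\ll\int_0^1\nu^{p-1}\sfQ^p\dd u$.
\end{proof}

\section{Lower bounds: two examples}\label{sec:lower}

In the first example the field is bounded, and the obstruction comes from slow
mixing. In the second one, it comes from the tails of the variables.

\subsection{A Boolean model}

Let $p>2$. Let $(L_i)_{i\in\Z^d}$ be i.i.d.\ nonnegative integers with
\begin{equation}\label{eq:radii}
\p(L_0\ge t)\le t^{-dp}/2\qquad\text{for all integers }t\ge1 .
\end{equation}
A site $i$ is \emph{covered} if $\abs{i-i'}<L_{i'}$ for some $i'$. This event
has a probability $\mu<1$. With independent symmetric signs $\omega_i$, put
\[
X_i=\un_{i\text{ covered}}-\mu+(1-\mu)\omega_i/2 .
\]
Large covered cubes play here the role of the long excursions of the renewal
chain in~\cite{DGM}.

\begin{proposition}
The field $X$ satisfies $\Mp$ and $\ND$.
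\begin{enumerate}
\item If equality holds in~\eqref{eq:radii}, there is $c>0$ such that, for any
cube $\Lambda$ with $n\ge1/c$ points, any $x\in[n^{1/p},cn]$ and any Gaussian
version $Z$,
\[
\p\big(S^*_\Lambda(X-Z)\ge x\big)\ge c\,nx^{-p}.
\]
\item There is a Gaussian version satisfying~\eqref{eq:as} if and only if
$\E L_0^{dp}<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The signs ensure $\ND$. Take $\calF_i=\sigma(L_i,\omega_i)$, so that
$\alpha=0$, and $r_k=2^{\lfloor k/d\rfloor}$. Define $X_i^{(k)}$ by using only
the centers $i'$ with $\abs{i'-i}\le r_k$, and centering. Then
$\E\abs{X_i-X_i^{(k)}}\ll\E(L_0^d\un_{L_0>r_k})$. This gives $\Mp$, and also
$\Mplus$ when $\E L_0^{dp}<\infty$.

Suppose that $L_i\ge t$ for some $i\in\Lambda$, where the integer $t$ is at
most the side of $\Lambda$. Then $\Lambda$ contains a covered cube of side
$t$, on which the sum of $X$ is at least $(1-\mu)t^d/2$. On the other hand,
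outside an event of probability at most $2n\exp(-c't^d)$, the sums of $Z$ over
all cubes of side $t$ in $\Lambda$ are at most $(1-\mu)t^d/4$.

For (1), let $t$ be the smallest integer with $(1-\mu)t^d\ge4x$. Since
$nx^{-p}\le1$, we have
$\p(\max_{i\in\Lambda}L_i\ge t)\ge1-\exp(-nt^{-dp}/2)\gg nx^{-p}$. The
Gaussian term is negligible in comparison.

For (2), sufficiency follows from Theorem~\ref{thm:main}. If
$\E L_0^{dp}=\infty$, the second Borel--Cantelli lemma shows that, almost
surely, $L_i\ge\abs i^{1/p}$ for infinitely many $i$ with positive
coordinates. We use the above observation with $N=\abs i$ and
$t=\lceil N^{1/p}\rceil$. The Gaussian probabilities are summable in $N$, so
$\limsup N^{-d/p}S^*_{\Lambda_N}(X-Z)\ge(1-\mu)/4$ almost surely.
\end{proof}

\subsection{Independent fields}

\begin{proposition}
Let $X$ be a centered i.i.d.\ field with finite positive variance, and let
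$p>2$. There is a Gaussian version satisfying~\eqref{eq:as} if and only if
$\E\abs{X_0}^p<\infty$.
\end{proposition}

\begin{proof}
Sufficiency follows from~\eqref{eq:quantile} and Theorem~\ref{thm:main}.
Conversely, single sites are boxes, so~\eqref{eq:as} implies that
$X_i=o(\abs i^{d/p})$ almost surely, for $i$ with positive coordinates. By the
second Borel--Cantelli lemma, $\sum_i\p(\abs{X_0}>\abs i^{d/p})<\infty$. This
means that $\E\abs{X_0}^p<\infty$.
\end{proof}

\end{document}
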